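\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calO}{{\cal O}}
\newcommand{\calL}{{\cal L}}
\newcommand{\Spec}{\mathop{\mathrm{Spec}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\title{Universality of the cohomology of moduli spaces of smooth plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every irreducible Hodge structure in the cohomology of a variety over $\Q$ occurs, up to a Tate twist, in the cohomology of the moduli space of smooth plane curves of degree $d$, for all large $d$ divisible by $4$. The same holds for $\ell$-adic Galois representations, with a possible extra twist by the quadratic character of $\Q(i)$ when complex conjugation acts as a scalar.
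\end{abstract}

\section{Introduction}

Let $U_{n,d}$ be the space of equations of smooth hypersurfaces of degree $d\ge 3$ in $\PP^n$, and let $M_{n,d}=U_{n,d}/\GL_{n+1}$ be the coarse moduli space. Both are affine varieties over $\Q$. Their cohomology therefore has a mixed Hodge structure and, with coefficients in $\Q_\ell$, an action of $\Gamma=\mathrm{Gal}(\Qbar/\Q)$. Our aim is to find out which Hodge structures and which Galois representations arise in this way.

Peters and Steenbrink \cite{PS} proved that
$$
H^\bullet(U_{n,d};\Q)\cong H^\bullet(M_{n,d};\Q)\otimes H^\bullet(\GL_{n+1};\Q),
$$
so up to Tate twists the answer is the same for the two spaces. In all their examples the cohomology is of Tate type, and Tommasi \cite{T} showed that $H^k(M_{n,d};\Q)=0$ for $0<k<(d+1)/2$. For the moduli spaces of abstract curves the answer is severely restricted: by \cite{DM} their cohomology is unramified at every prime $p\ne\ell$. We show that nothing of the kind holds for hypersurfaces, already for $n=2$.

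We give a criterion (Theorem \ref{criterion}) for a sequence of homology classes to generate the homology of all varieties over $\Q$. It is satisfied by the classes of the real loci of the spaces $M_{2,d}$, oriented by means of the discriminant. To state the outcome, put $N=\dim M_{2,d}=\binom{d+2}{2}-9$, let $\epsilon$ be the quadratic character of $\Q(i)$, and call an irreducible subquotient a \emph{constituent}.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over $\Q$. The following holds for all sufficiently large $d$ divisible by $4$.
\begin{enumerate}
\item[(a)] Every constituent of the Hodge structure $H^\bullet(X;\Q)$ is a Tate twist of a constituent of $H^N(M_{2,d};\Q)$.
\item[(b)] Let $\ell$ be any prime and $\rho$ a constituent of the $\Gamma$-module $H^\bullet(X;\Q_\ell)$. Then a Tate twist of $\rho$ or of $\rho\otimes\epsilon$ is a constituent of $H^N(M_{2,d};\Q_\ell)$. If complex conjugation does not act on $\rho$ as a scalar, then a Tate twist of $\rho$ itself is a constituent.
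\end{enumerate}
\end{theorem}

\vspace{2mm}\noindent{\bf Examples} (Details for 2--4 are at the end of Sect.~\ref{moduli}.)
\begin{enumerate}
\item For $d=3,5$ the space $M_{2,d}$ has the rational cohomology of a point \cite{V,G,PS}. For $d=4$ the only further group is $H^6\simeq\Q(-6)$, see \cite{L}. Banerjee \cite{Ba} found Hodge structures coming from the moduli of elliptic curves in the leading error term for the class of $U_{n,d}$ in the Grothendieck ring. By Theorem \ref{main}, every simple abelian variety over $\Q$ and every modular form of weight at least $2$, of any level, eventually contributes to $H^N(M_{2,d})$.
\item There is an absolute constant $C$ such that $H^N(M_{2,d};\Q_\ell)$ is ramified at the prime $p\neq\ell$ whenever $4\mid d$ and $d\ge C\log p$. For such $p$ and $d$, the space $U_{2,d}$ has no smooth compactification over $\mathbb{Z}_p$ with relative normal crossing boundary.
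\item The group $\Gamma$ acts faithfully on $\bigoplus_d H^N(M_{2,d};\Q_\ell)(N)$.
\item For large $d$ divisible by $4$, the number of smooth plane curves of degree $d$ over $\mathbb{F}_p$ is not a quasi-polynomial in $p$.
\end{enumerate}

\noindent{\bf Remark}
The models for Theorem \ref{main} are the universality theorems of Mn\"ev \cite{Mn}, Belkale and Brosnan \cite{BB} and Vakil \cite{Va}. Like them, we compute with points and lines in the manner of von Staudt. Those theorems concern realization spaces, classes in a Grothendieck ring, or singularities. They do not say that a given motive survives in the cohomology of a given smooth space, where the contributions of different strata may cancel. We exclude cancellation by following one explicit class through a chain of residues. For real regions as a source of such classes see \cite{BD} and, for configurations of points in the plane, \cite{KL}. Mn\"ev-type behaviour of the point counts of these configuration spaces was predicted in \cite{I}.

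We do not treat other degrees, or $n\ge 3$, and we do not know whether the twist by $\epsilon$ can always be avoided. It would be interesting to settle these points.

\section{Properties of real fundamental classes}\label{real}

Varieties are defined over $\Q$ and need not be geometrically irreducible. We write $H_k(X)$ for the rational Borel--Moore homology of $X(\C)$, the dual of $H^k_c$. It has a mixed Hodge structure, and $\Gamma$ acts on $H_k(X)\otimes\Q_\ell$ for every $\ell$. Complex conjugation $\sigma\in\Gamma$ acts through the involution of $X(\C)$. A $\Q$-linear map that respects all these structures will be called \emph{admissible}. We need the following facts.

\vspace{1ex}\noindent 1. Proper push-forward and \'etale pull-back are admissible. So are all maps in the exact sequence
$$
H_k(Z)\to H_k(X)\to H_k(X\setminus Z)\stackrel{\partial}{\to} H_{k-1}(Z)
$$
of a closed subvariety $Z\subset X$. No Tate twists occur here.

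\vspace{1ex}\noindent 2. Let $K$ be a finitely generated field of transcendence degree $k$ over $\Q$. We put
$$
H(K)=\varinjlim H_k(X^\circ),
$$
where $X^\circ$ runs over the dense open subsets of a model of $K$. This is a union of finite-dimensional spaces with the structures above. If $D$ is a prime divisor on a smooth model, the maps $\partial$ give an admissible map $\partial_D:H(K)\to H(\Q(D))$.

\vspace{1ex}\noindent 3. By a \emph{form} on $K$ we mean a non-zero element $\omega\in\Omega^k_{K/\Q}$. Choose a smooth model $X$ on which $\omega$ has no zeros or poles. Then $\omega$ orients the closed submanifold $X(\R)\subset X(\C)$, and we obtain a class $[\omega]\in H(K)$. For $k=0$ it is the sum of the real points, weighted by the sign of $\omega$.

The class does not change when $\omega$ is multiplied by a square. It is therefore also defined for rational sections of $\Omega^k_X\otimes\lambda^{\otimes 2}$, with $\lambda$ any line bundle, and we call these forms as well. We write $\omega\sim\omega'$ if the two forms differ by a square and a rational constant. In that case $[\omega]=\pm[\omega']$.

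\vspace{2ex}\noindent{\bf Definition}
For classes $\alpha$ and $\beta$ we write $\alpha\succ\beta$ if some admissible map sends $\alpha$ to $\beta$. For forms we write $\omega$ instead of $[\omega]$ in this relation.

\vspace{2ex}
The relation is transitive. For fixed $\alpha$, the classes $\beta$ in a given group with $\alpha\succ\beta$ form a $\Q$-vector space. The next lemma is the topological counterpart of the second residue map for Witt groups (cf.~\cite{HWXZ}).

\begin{lemma}\label{residue}
Let $D$ be a prime divisor on a smooth model of $K$, with local equation $t$. Suppose that $\omega\sim\frac{dt}{t}\wedge\eta$, where $\eta$ is regular along $D$ and $\eta|_D\neq0$. Then $\omega\succ\eta|_D$.
\end{lemma}
{\em Proof } Shrink the model $X$ so that $D=\{t=0\}$ is smooth and $dt\wedge\eta$ has no zeros or poles. Orient $X(\R)$ by $dt\wedge\eta$. Up to sign, $[\omega]$ is represented by the chain $\{t>0\}-\{t<0\}$. Each of the two terms contributes the same boundary, namely $D(\R)$ oriented by $\eta$, up to a common sign. Hence $\partial_D[\omega]=\pm2[\eta|_D]$. $\square$

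\vspace{2ex}
Thus we may take a residue along any divisor on which the order of $\omega$ is \emph{odd}, whether it is a zero or a pole.

Now let $D$ be a divisor with normal crossings, not necessarily strict, on a smooth irreducible variety $X$. Let $D^{(m)}$ be the smooth variety of points of $X$ together with an ordered $m$-tuple of distinct local branches of $D$ through the point. It is the normalization of the normal crossing divisor that the remaining branches cut out on $D^{(m-1)}$. Applying Lemma \ref{residue} $m$ times, we get:

\begin{lemma}\label{ncd}
Let $\omega$ be a nowhere vanishing section of $\Omega^k_X(D)\otimes\lambda^{\otimes2}$. On every irreducible component of $D^{(m)}$ the iterated Poincar\'e residue satisfies $\omega\succ\mathrm{Res}\,\omega$.
\end{lemma}

\section{A criterion for universality}\label{crit}

We consider an infinite sequence of varieties $V_d$ and classes $c_d\in H_{N_d}(V_d)$.

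\begin{theorem}\label{criterion}
Suppose that for every $r\ge1$ and every form $\omega$ on $\Q(x_1,\dots,x_r)$ we have $c_d\succ\omega$ for all large $d$. Then:
\begin{enumerate}
\item For every $K$ and every $\sigma$-invariant $\gamma\in H(K)$ we have $c_d\succ\gamma$ for all large $d$.
\item For every variety $X$ and all large $d$, the assertions (a) and (b) of Theorem \ref{main} hold with $H_\bullet(X)$ and $H_{N_d}(V_d)$ in place of the cohomology of $X$ and of $M_{2,d}$.
\end{enumerate}
\end{theorem}
{\em Proof of 1. } Suppose first that $\gamma=[\omega]$. Write $K$ as the function field of a hypersurface $F(x_1,\dots,x_k,y)=0$, with $x_1,\dots,x_k$ a transcendence basis. Then $\omega$ is the restriction of some $\phi\,dx_1\wedge\dots\wedge dx_k$ with $\phi\in\Q(x_1,\dots,x_k,y)$. Apply the hypothesis and Lemma \ref{residue} to $\frac{dF}{F}\wedge\phi\,dx_1\wedge\dots\wedge dx_k$.

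For general $\gamma$ we use semi-algebraic chains, as in the comparison of the various definitions of periods \cite{HM}. Represent $\gamma$ by a $\sigma$-invariant class on a smooth closed subvariety $X$ of an affine space. Write the coordinates as $u+iv$ and separate real and imaginary parts in the equations. This gives a variety $R$ over $\Q$ with $R(\R)=X(\C)$.

The one-point compactification of $R(\R)$ has a semi-algebraic triangulation defined over the real algebraic numbers \cite[Ch.~9]{BCR}. The finite part of its $k$-skeleton lies in $Y(\R)$ for a closed subvariety $Y\subset R$ over $\Q$ of dimension at most $k$. So $\gamma$ is the image of a class $\delta\in H_k^{\rm BM}(Y(\R))$.

Let $Y_j$ be a $k$-dimensional component of $Y$. Choose a smooth dense affine open subset $Y_j^\circ$ that meets no other component and carries a form $\omega_j$ without zeros or poles. On $Y_j^\circ(\R)$ the class $\delta$ is the orientation given by $\omega_j$, multiplied by a locally constant function with values in $\Q$. By quantifier elimination, each of the finitely many connected components of $Y_j^\circ(\R)$ is a Boolean combination of sets $\{g>0\}$, where the $g$ are polynomials over $\Q$. Outside $\{g=0\}$ the characteristic function of $\{g>0\}$ is $(1+\mathrm{sign}\,g)/2$, and a product of signs is the sign of the product. It follows that the image of $\delta$ in $H(\Q(Y_j))$ is a $\Q$-linear combination of classes $[g\omega_j]$. By the first case, $c_d\succ\delta$ in $\bigoplus_jH(\Q(Y_j))$ for large $d$.

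Finally put $Y'=Y\times\Spec\Q(i)$ and let $\pi:Y'\to X$ be the morphism $(u,v)\mapsto u+iv$. It is finite over a dense open subset of $X$. Moreover, any subvariety of $Y'$ of dimension less than $k$ can be avoided by shrinking $X$. Pull-back to $Y'$ followed by $\pi_*$ therefore gives an admissible map $\bigoplus_jH(\Q(Y_j))\to H(K)$. The space $Y'(\C)$ consists of two copies of $Y(\C)$. On $Y(\R)$ the map $\pi$ is the inclusion into $X(\C)$ for one copy, and its complex conjugate for the other. Hence $\delta$ is sent to $\gamma+\sigma\gamma=2\gamma$.

\vspace{1ex}\noindent{\em Proof of 2. } We use induction on $k=\dim X$. By the exact sequence in Sect.~\ref{real} and resolution of singularities, we may assume that $X$ is smooth, projective and irreducible, with function field $K$. By the Lefschetz theorems, each $H_j(X)$ with $j\ne k$ is a Tate twist of a quotient of the homology of a smooth hyperplane section. The kernel of $H_k(X)\to H(K)$ comes from a subvariety of smaller dimension. It remains to treat the image $E\subset H(K)$.

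Consider the corresponding subspace for $X\times\Spec\Q(i)$,
$$
E'=E\otimes H_0(\Spec\Q(i)).
$$
As a Hodge structure it is $E\oplus E$, and its $\sigma$-invariants are the pairs $(\gamma,\sigma\gamma)$. As a $\Gamma$-module, $E'\otimes\Q_\ell$ is the sum of $E\otimes\Q_\ell$ and its twist by $\epsilon$. Apply part 1 to a basis of the invariants. For large $d$ we obtain finitely many admissible maps on $H_{N_d}(V_d)$, the sum $I$ of whose images contains all these invariants. Every constituent of $I$ is a constituent of $H_{N_d}(V_d)$.

The first projection $I\cap E'\to E$ is a surjective morphism of Hodge structures, which proves (a). Next, $\sigma$ acts as $-1$ on $E'/(I\cap E')$. So every constituent of $E'\otimes\Q_\ell$ with a non-zero $\sigma$-invariant vector is a constituent of $I\otimes\Q_\ell$. If $\rho$ is a constituent of $E\otimes\Q_\ell$, at least one of $\rho$ and $\rho\otimes\epsilon$ has such a vector, and both do unless $\sigma$ acts on $\rho$ as a scalar. This proves (b). $\square$

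\section{Configurations of points in the plane}\label{config}

The goal of this section is to obtain every form on a rational function field, by successive residues, from one form on the space of $d$ points in $\PP^2$. That form involves the determinants of all triples of points, and most of these factors are unwanted. We dispose of them by using the points in infinitely near pairs, so that the unwanted factors become squares.

\vspace{1ex}\noindent We use the following notation:
\begin{itemize}
\item $P=\{(1:0:0),(0:1:0),(0:0:1),(1:1:1)\}$. The point $(x:y:1)$ is written $(x,y)$.
\item A line is given by a linear form $L$, written affinely as $Ax+By+C$. We put $Q(L)=\prod_{p\in P}L(p)=ABC(A+B+C)$.
\item $\calL_0=\{x,\ x-1,\ y,\ y-1,\ x-y,\ 1\}$: the six lines joining two points of $P$.
\item $[q\,q'q'']$: the determinant of three points.
\item $\nu(q)$: the standard nowhere vanishing section of $\Omega^2_{\PP^2}(3)$ in the variable $q$.
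\end{itemize}

\noindent{\bf Definition}
A \emph{state} $(K,\omega,\calL,s)$ consists of a finitely generated field $K$, a form $\omega$ on $K$, a finite set $\calL$ of lines in $\PP^2_K$, and an even integer $s\ge0$ with $\#\calL\equiv s/2\pmod 2$. To it we attach the form
$$
\Phi(K,\omega,\calL,s)=\prod_i\prod_{L\in\calL}L(q_i)\ \prod_{i<j}\prod_{p\in P}[q_iq_jp]\ \prod_{i<j<k}[q_iq_jq_k]\cdot\omega\wedge\bigwedge_i\nu(q_i)
$$
on the function field of $(\PP^2_K)^s$, with coordinates $q_1,\dots,q_s$.

\vspace{2ex}
The degree in each $q_i$ is $\#\calL+4(s-1)+\binom{s-1}{2}+3$. This is even, so we do have a form in the sense of Sect.~\ref{real}. Since $s$ is even, rescaling the equation of a line changes the form by a square. For $4\mid d$ we put
$$
\Phi_d=\Phi(\Q,1,\calL_0,d-4).
$$
Up to a constant, $\Phi_d$ is the product of all determinants of triples among $d$ points, four of which are fixed at $P$, times $\bigwedge\nu(q_i)$.

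\begin{lemma}\label{move}
\begin{enumerate}
\item Let $s\ge2$, and let $z\notin P$ be a point lying on exactly two lines $L_1,L_2$ of $\calL$. Put $\Lambda=L_1+tL_2$, with $t$ a new variable. Then
$$
\Phi(K,\omega,\calL,s)\succ\Phi\Bigl(K(t),\ \omega\wedge Q(\Lambda)\frac{dt}{t},\ \calL\cup\{\Lambda\},\ s-2\Bigr).
$$
\item Let $D$ and $\eta$ be as in Lemma \ref{residue}. Let $\overline{\calL}$ be the set of lines over $\Q(D)$ that are the reduction of an odd number of lines of $\calL$. Then
$$
\Phi(K,\omega,\calL,s)\succ\Phi(\Q(D),\eta|_D,\overline{\calL},s).
$$
\end{enumerate}
\end{lemma}
{\em Proof } 1. Write $q,q'$ for the last two points, and let $S$ consist of $P$ and the other $q_i$, so that $\#S=s+2$. The part of $\Phi$ that involves $q$ or $q'$ is
$$
(L_1L_2\Theta)(q)\cdot(L_1L_2\Theta)(q')\cdot\prod_{w\in S}[q\,q'w]\cdot\nu(q)\wedge\nu(q').
$$
Here $\Theta(q)$ is the product of the remaining $L(q)$ and of all $[q\,q_i\,p]$ and $[q\,q_i\,q_j]$. The assumptions on $z$ give $\Theta(z)\neq0$.

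Use $L_1,L_2$ as affine coordinates centred at $z$. This change of coordinates multiplies each of the $s+2$ determinants and each of the two forms $\nu$ by the same element of $K^*$, so its total effect is a square. Take the residues along $L_1(q)=0$ and then along $L_2(q)=0$. This puts $q=z$ and leaves the factor $\Theta(z)$.

Now blow up $q'=z$ by setting $L_1(q')=rt$ and $L_2(q')=-r$. Then $\nu(q')=\pm r\,dr\wedge dt$ and $[z\,q'w]=r\Lambda(w)$. Up to sign the expression becomes
$$
r^{s+6}\,\Theta(z)\Theta(q')\ t\prod_{w\in S}\Lambda(w)\cdot\frac{dr}{r}\wedge dt .
$$
As $s$ is even, Lemma \ref{residue} applies to the divisor $r=0$. On it, $\Theta(z)\Theta(q')$ is a non-zero square. What remains is equivalent to $Q(\Lambda)\frac{dt}{t}\cdot\prod_i\Lambda(q_i)$, as required.

2. Scale the equations of the lines so that they are regular and non-zero along $D$, and apply Lemma \ref{residue} to $D\times(\PP^2)^s$. Two lines with the same reduction contribute a square. $\square$

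\vspace{2ex}
A \emph{move} is an application of part 1, possibly followed by part 2 for a divisor $t=t_0$. It lowers $s$ by $2$. We need six moves.

Move (0) uses the lines $x-y$ and $1$, which meet at $(1:1:0)$. Here $Q(\Lambda)=-t^2$. With $a=-t$, the move adjoins a new variable $a$ and the line $x-y-a$, and it replaces $\omega$ by $\omega\wedge da/a$.

In the other five moves, $Q(\Lambda)/t$ has a simple zero or pole at $t_0$ and we take the residue there. The field does not change, and $\omega$ is multiplied, up to equivalence, by the factor in the last column. The line $\Lambda|_{t=t_0}$ is added to $\calL$, except in move (3), where it cancels $L_1$.
$$
\begin{array}{c|c|c|c|c|c|c}
 & L_1 & L_2 & Q(\Lambda)/t & t_0 & \Lambda|_{t=t_0} & \mbox{factor}\\ \hline
(1) & x{-}y{-}a & y{-}b & (t{-}1)(a{+}tb)(a{+}tb{-}t)/t & 1 & x{-}a{-}b & (a{+}b)(a{+}b{-}1)\\
(2) & x{-}y & x{-}a & t(1{+}t)a(1{-}a) & -1 & a{-}y & a(a{-}1)\\
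(3) & x{-}y{-}a & x & (1{+}t)a(t{-}a)/t & 0 & x{-}y{-}a & 1\\
(4) & x{-}a & y{-}b & -(a{+}tb)(1{+}t{-}a{-}tb) & -a/b & x{-}ay/b & a{-}b\\
(5) & ux{-}y & x{-}c & (u{+}t)c(u{+}t{-}1{-}tc) & -u & uc{-}y & c(uc{-}1)
\end{array}
$$

Call a state \emph{clean} if $\calL\supset\calL_0$ and no line of $\calL\setminus\calL_0$ passes through $(1:1:0)$. Say that a non-zero $b\in K$ is \emph{stored} if the lines $x-b$ and $y-b$ belong to $\calL$.

\begin{lemma}\label{gates}
Start from a clean state with $s$ large enough for the stated number of moves, and let $a$ be a new variable. One can pass to a clean state over $K(a)$ in which $a$ and all previously stored elements are stored, and whose form is $\omega\wedge\psi\,da/a$, for each of the following $\psi$:
\begin{enumerate}
\item[(A)] $\psi=1$, in $4$ moves;
\item[(B)] $\psi=(a+b)(a+b-1)$, for any stored $b$, in $5$ moves;
\item[(C)] $\psi=c(ac/b-1)$, for any stored $b\ne c$, in $7$ moves.
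\end{enumerate}
\end{lemma}
{\em Proof } For (A), begin with move (0). Then make move (1) at the point $(a,0)$, which adds $x-a$, and move (2) at $(a,a)$, which adds $y-a$. Both have the factor $a(a-1)$. Finish with move (3) at $(0,-a)$, which deletes $x-y-a$.

For (B), insert move (1) at $(a+b,b)$ just before the deletion. It adds $x-a-b$ and gives the factor $\psi$.

For (C), first carry out (A). Then make move (4) at $(a,b)$ and at $(b,a)$. This adds the lines $y=bx/a$ and $y=ax/b$, and the product of the two factors is $-(a-b)^2$. Finish with move (5) for $u=a/b$, at the point $(c,ac/b)$. It gives the factor $\psi$.

We must check that each point used lies on exactly two lines. For move (0) this is cleanness. None of the other points is rational over $K$. Such a point is therefore not in $P$, and it lies on at most one line defined over $K$, which in every case is one of $L_1,L_2$. The lines not defined over $K$ that are present at the time of the move are among
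$$
x-y=a,\quad x=a,\quad y=a,\quad x=a+b,\quad y=bx/a,\quad y=ax/b .
$$
Substitution shows that exactly one of those present passes through the point. Here $b\neq0$ is used at $(a+b,b)$, and $b\ne c$ at $(c,ac/b)$. Finally, no line defined over $K$ is removed, and none of the new lines that remain passes through $(1:1:0)$. $\square$

\vspace{2ex}
A \emph{program} of length $m$ is a sequence $u_1,\dots,u_m$ of non-zero elements of $\Q(a_1,\dots,a_r)$, where $r\ge1$, of the following kind. For $k\le r$ we have $u_k=a_k$. For $k>r$ we have $u_k=1-u_i$ or $u_k=u_i/u_j$, with $i,j<k$ and $i\ne j$.

Every non-zero rational function is the last term of a program. Indeed, an element $u\neq1$ can be repeated as $1-(1-u)$, so we obtain $1$, inverses and products. We then obtain $u-v=u(1-v/u)$ for $u\neq v$, and $-1=(u-v)/(v-u)$, and hence sums. Each arithmetic operation takes a bounded number of steps.

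\begin{theorem}\label{machine}
Let $g\in\Q(a_1,\dots,a_r)$ with $g\ne0,1$, and let $1-g$ be the last term of a program of length $m$. If $4\mid d$ and $d\ge 28m$, then
$$
\Phi_d\succ g\,\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_r}{a_r}.
$$
In particular, every form $\omega$ on $\Q(a_1,\dots,a_r)$ satisfies $\Phi_d\succ\omega$ for all large $d$ divisible by $4$.
\end{theorem}
{\em Proof } The state $(\Q,1,\calL_0,d-4)$ is clean. We apply Lemma \ref{gates} repeatedly, keeping all new variables algebraically independent.

First introduce $a_1,\dots,a_r$ by (A). For $k=r+1,\dots,m$ introduce \emph{two} variables $a_k$ and $a_k'$ by the same rule: by (B) with $b=a_i$ if $u_k=1-u_i$, and by (C) with $b=a_i$, $c=a_j$ if $u_k=u_i/u_j$. Then introduce a single variable $a_{m+1}$ by (B) with $b=a_m$. This takes at most $4r+14(m-r)+5\le(d-4)/2$ moves.

Use up the remaining moves by repeating (A), breaking off the last repetition if necessary. Each repetition contributes $da/a$ for a further variable $a$, or $(a-1)\,da$ if it is broken off after two moves. We have now reached $s=0$, where $\Phi$ is simply the form of the state.

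We remove the variables by Lemma \ref{residue}, in the reverse order of their introduction. The variables used for padding disappear by residues at $a=0$ or $a=1$, which leave constants. For the other variables we compute:
\begin{itemize}
\item in case (B), the residue of $\psi\,da/a$ along $a=1-b$ is equivalent to $1-b$;
\item in case (C), the residue of $\psi\,da/a$ along $a=b/c$ is equivalent to $c$.
\end{itemize}
So removing $a_{m+1}$ leaves the factor $G=1-a_m$. For $k=m,\dots,r+1$, removing $a_k'$ and $a_k$ leaves the same factor twice, and we discard this square. At the same time $1-a_i$ or $a_i/a_j$ is substituted for $a_k$ in $G$.

At each stage, $G$ is a function of $a_1,\dots,a_k$ that is regular at $(u_1,\dots,u_k)$ and takes the value $g\ne0$ there. It is thus a unit along the next divisor, and Lemma \ref{residue} applies. At the end $G=g$.

For the last assertion, the excluded case $g=1$ is equivalent to $g=4$. $\square$

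\section{Moduli of smooth plane curves}\label{moduli}

Let $d\ge8$ be divisible by $4$. Let $\PP$ be the projective space of ternary forms of degree $d$, and $\Sigma\subset\PP$ the hypersurface of singular curves. Its equation $\Delta$ is irreducible of degree $3(d-1)^2$, and $M_{2,d}=(\PP\setminus\Sigma)/\PGL_3$.

Let $\PP^\circ\subset\PP$ be the open set of stable curves, in the sense of \cite{MFK}, with trivial stabilizer. The quotient $W=\PP^\circ/\PGL_3$ is smooth of dimension $N$, and $\PP^\circ\to W$ is a principal bundle. Let $D\subset W$ be the image of $\Sigma\cap\PP^\circ$. Then $W\setminus D$ is open in $M_{2,d}$.

Dividing the standard twisted volume form of $\PP$ by $\Delta$, we obtain a nowhere vanishing $\mathrm{SL}_3$-invariant section $\mu$ of $\Omega^{\rm top}_\PP(\Sigma)\otimes\calO(e)$, where
$$
e=\binom{d+2}{2}-3(d-1)^2=3-5\binom{d-1}{2}. \leqno{(*)}
$$
Since $4\mid d$, the number $e$ is even. Moreover $3\mid de$, so the centre of $\mathrm{SL}_3$ acts trivially on $\calO(e/2)$. This bundle therefore descends to a line bundle $\lambda$ on $W$. Contracting $\mu$ with a basis of the Lie algebra of $\PGL_3$, we get a nowhere vanishing section $\omega_d$ of $\Omega^N_W(D)\otimes\lambda^{\otimes2}$.

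\begin{lemma}\label{extend}
The class $[\omega_d]$ is the restriction of a class $c_d\in H_N(M_{2,d})$.
\end{lemma}
{\em Proof } We first show that the locus $Z=M_{2,d}\setminus(W\setminus D)$ of curves with a non-trivial projective automorphism has codimension at least $2$. Such an automorphism has finite order. Diagonalize it so that $x_0$ and $x_1$ have different eigenvalues. An eigenspace on forms of degree $d$ cannot contain two monomials whose ratio is $x_0/x_1$, so its codimension is at least $\sum_{j=0}^d j/2=d(d+1)/4$. There are countably many conjugacy classes of elements of finite order, each of dimension at most $6$. Hence $Z$ has codimension at least $d(d+1)/4-6\ge2$.

It follows that $H^{\rm BM}_{N-1}(Z(\R))=0$. The fundamental class of $(W\setminus D)(\R)$, oriented by $\omega_d$, therefore extends to $M_{2,d}(\R)$. We take for $c_d$ its image in $H_N(M_{2,d})$. $\square$

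\vspace{2ex}\noindent The link with the previous section is:

\begin{lemma}\label{mainlemma}
$\omega_d\succ\Phi_d$.
\end{lemma}
Granting this for the moment, we see from Theorem \ref{machine} that the classes $c_d$ satisfy the hypothesis of Theorem \ref{criterion}. We conclude:

\begin{theorem}\label{universal}
Let $K$ be a finitely generated field over $\Q$ and let $\gamma\in H(K)$ be invariant under complex conjugation. For all large $d$ divisible by $4$ there is an admissible map $H_N(M_{2,d})\to H(K)$ that sends $c_d$ to $\gamma$.
\end{theorem}
As $M_{2,d}$ has only quotient singularities, Poincar\'e duality gives $H_N(M_{2,d})\cong H^N(M_{2,d};\Q)(N)$. Likewise $H_j(X)$ is a Tate twist of $H^{2\dim X-j}(X;\Q)$ for $X$ smooth and irreducible. So the second part of Theorem \ref{criterion} is Theorem \ref{main}.

\vspace{2ex}
We come to the {\bf proof of Lemma} \ref{mainlemma}. Let $Y$ be the space of ordered $d$-tuples $(\ell_1,\dots,\ell_d)$ of lines, no three of which are concurrent. We regard the $\ell_i$ as points of the dual plane. The curve $f=\ell_1\cdots\ell_d$ has $\delta=\binom d2$ nodes $p_{ij}=\ell_i\cap\ell_j$.

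These nodes impose independent conditions on forms of degree $d$, because $\prod_{k\ne i,j}\ell_k$ vanishes at all of them except $p_{ij}$. So near $f$ the divisor $\Sigma$ has normal crossings, with one branch for each node. The branches intersect in dimension $\binom{d+2}{2}-1-\delta=2d$.

Ordering the nodes lexicographically gives a morphism $Y\to\Sigma^{(\delta)}$, where we work over the open set on which $\Sigma$ has normal crossings. It is injective, since $\ell_i$ is the line through the points $p_{ij}$. Both varieties are smooth of dimension $2d$, so it is an open immersion.

\vspace{1ex}\noindent{\bf Claim}: {\it The iterated residue of $\mu$ on $Y$ is a non-zero constant multiple of
$$
\prod_{i<j<k}[\ell_i\ell_j\ell_k]^{-5}\cdot\bigwedge_i\nu(\ell_i).
$$}
Indeed, the residue is a nowhere vanishing section of $\Omega^{2d}_Y\otimes\calO(e,\dots,e)$. The complement of $Y$ in $(\PP^2)^d$ is the union of the irreducible divisors $[\ell_i\ell_j\ell_k]=0$. So the residue is a constant multiple of $\prod[\ell_i\ell_j\ell_k]^{m_{ijk}}\bigwedge\nu(\ell_i)$ for certain integers $m_{ijk}$. Renumbering the lines only reorders the branches, which changes the residue by a sign. Hence all $m_{ijk}$ have the same value $m$. Comparing degrees in $\ell_1$ gives $3+m\binom{d-1}{2}=e$, and $m=-5$ by $(*)$. This proves the Claim.

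\vspace{1ex}
It remains to pass to the quotient. The curve $f$ is stable, by the Hilbert--Mumford criterion, because all its points have multiplicity less than $d/3$. Its stabilizer is trivial for a general point of $Y$. To see this, note that the kernel of the action of the symmetric group $S_d$ on $Y/\PGL_3$ is a normal subgroup. It contains no $3$-cycle, since a projectivity fixing four lines in general position is the identity. So the kernel is trivial, and the action is generically free.

We have $Y=\PGL_3\times Y_0$, where $Y_0$ is the subvariety on which $\ell_1,\dots,\ell_4$ are the four points of $P$. Thus $Y_0$ is birational to a component of $D^{(\delta)}$. Taking residues commutes, up to sign, with the contraction that produces $\omega_d$ from $\mu$. On $Y_0$ this contraction replaces $\nu(\ell_1)\wedge\dots\wedge\nu(\ell_4)$ by a non-zero constant. By the Claim, the iterated residue of $\omega_d$ on $Y_0$ is therefore a constant multiple of
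$$
\prod_{i<j<k}[\ell_i\ell_j\ell_k]^{-5}\cdot\bigwedge_{i\ge5}\nu(\ell_i)\ \sim\ \Phi_d .
$$
Lemma \ref{ncd} now completes the proof. \hfill$\square$

\vspace{2ex}
We end with the {\bf details for the Examples} in the Introduction.

For Example 2, apply Theorem \ref{machine} to $g=a(a^2-p)$. By the binary expansion of $p$, the function $1-g$ has a program of length $O(\log p)$. Taking the residue along $a^2=p$, we find
$$
c_d\succ[\sqrt p\,]-[-\sqrt p\,]\in H_0(\Spec\Q(\sqrt p))
$$
for $d\ge C\log p$. The inertia group at $p$ moves this class, so it acts non-trivially on $H_N(M_{2,d})\otimes\Q_\ell$. For $p\neq\ell$ it then acts non-trivially on $H^N(M_{2,d};\Q_\ell)$, which injects into $H^N(U_{2,d};\Q_\ell)$ by \cite{PS}. A compactification as in the Example would make the latter group unramified at $p$.

For Example 3, let $\alpha$ be a real algebraic number, and apply Theorem \ref{universal} to the class of the point $\alpha$ in $H_0(\Spec\Q(\alpha))$. An element of $\Gamma$ that acts trivially on all the groups $H_N(M_{2,d})\otimes\Q_\ell$ must fix every conjugate of $\alpha$. The conjugates of the real algebraic numbers generate $\Qbar$.

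For Example 4, let $E$ be an elliptic curve over $\Q$. Then $H_1(E)$ injects into $H(\Q(E))$, and it has a non-zero $\sigma$-invariant class. By Theorem \ref{universal}, $H^N(M_{2,d};\Q_\ell)$ has a constituent of weight $2N-1$ for large $d$. This constituent cannot cancel in the Euler characteristic. Indeed, $H^j(M_{2,d};\Q_\ell)$ has weights at most $2j$, and it vanishes for $j>N$ because $M_{2,d}$ is affine.

The isomorphism of \cite{PS} is defined by algebraic cycles over $\Q$, so it respects the action of $\Gamma$. Hence the virtual $\Gamma$-module $\sum_j(-1)^jH^j_c(U_{2,d};\Q_\ell)$ has a non-zero part of odd weight. Suppose that $\#U_{2,d}(\mathbb{F}_p)$ were a quasi-polynomial in $p$. By the trace formula and Chebotarev's theorem, this virtual module would be a combination of powers of the cyclotomic character on an open subgroup of $\Gamma$. All its weights would then be even, a contradiction.

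\begin{thebibliography}{HWXZ}
\bibitem[Ba]{Ba} I.~Banerjee, Error terms for the motives of discriminant complements and a Cayley--Bacharach theorem, arXiv:2403.07272.
\bibitem[BB]{BB} P.~Belkale and P.~Brosnan, Matroids, motives, and a conjecture of Kontsevich, Duke Math. J. 116 (2003), 147--188.
\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, {\it Real algebraic geometry}, Springer, 1998.
\bibitem[BD]{BD} F.~Brown and C.~Dupont, Positive geometries and canonical forms via mixed Hodge theory, arXiv:2501.03202.
\bibitem[DM]{DM} P.~Deligne and D.~Mumford, The irreducibility of the space of curves of given genus, Publ. Math. IH\'ES 36 (1969), 75--109.
\bibitem[G]{G} A.G.~Gorinov, Real cohomology groups of the space of nonsingular curves of degree 5 in $\C\PP^2$, Ann. Fac. Sci. Toulouse Math. 14 (2005), 395--434.
\bibitem[HM]{HM} A.~Huber and S.~M\"uller-Stach, {\it Periods and Nori motives}, Springer, 2017.
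\bibitem[HWXZ]{HWXZ} J.~Hornbostel, M.~Wendt, H.~Xie and M.~Zibrowius, The real cycle class map, arXiv:1911.04150.
\bibitem[I]{I} K.~Isham, An algorithm for counting arcs in higher-dimensional projective space, arXiv:2108.01024.
\bibitem[KL]{KL} A.~Kuhrs and A.~Lisitsyn, Positive geometry of oriented matroid strata, arXiv:2611.32956.
\bibitem[L]{L} E.~Looijenga, Cohomology of ${\cal M}_3$ and ${\cal M}_3^1$, Contemp. Math. 150 (1993), 205--228.
\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, {\it Geometric invariant theory}, third edition, Springer, 1994.
\bibitem[Mn]{Mn} N.E.~Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, Lecture Notes in Math. 1346, Springer, 1988, 527--543.
\bibitem[PS]{PS} C.A.M.~Peters and J.H.M.~Steenbrink, Degeneration of the Leray spectral sequence for certain geometric quotients, Mosc. Math. J. 3 (2003), 1085--1095.
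\bibitem[T]{T} O.~Tommasi, Stable cohomology of spaces of non-singular hypersurfaces, Adv. Math. 265 (2014), 428--440.
\bibitem[V]{V} V.A.~Vassiliev, How to calculate homology groups of spaces of nonsingular algebraic projective hypersurfaces, Proc. Steklov Inst. Math. 225 (1999), 121--140.
\bibitem[Va]{Va} R.~Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. 164 (2006), 569--590.
\end{thebibliography}

\end{document}
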